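\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage[headings]{fullpage}

\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\XX}{\mathbb X}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ver}{vert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Entropy of convex lattice polytopes]{Entropy of convex lattice polytopes in any dimension and limit shapes}
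\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every dimension, the logarithm of the number of convex lattice polytopes close to a large convex body is asymptotically a universal multiple of its affine surface area. We deduce the asymptotics of the maximal number of vertices, and we solve Vershik's limit shape problem for every convex body in $\RR^3$.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq2$ be an integer and let $K\subset\RR^d$ be a convex body, i.e., a compact convex set with interior points. For real $t>0$, let $\cP_t$ be the class of $d$-dimensional convex polytopes with vertices in $\Lambda_t:=t^{-1}\ZZ^d$, and let $\cP_t(K)$ consist of those contained in $K$. Write $v(P)$ for the number of vertices of $P$. The two quantities
\begin{equation}\label{two}
\log\card\cP_t(K)\qquad\hbox{and}\qquad\max_{P\in\cP_t(K)}v(P)
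\end{equation}
are of order $t^\alpha$ as $t\to\infty$, where
$$
\alpha:=\frac{d(d-1)}{d+1}
$$
(see \cite{andrews,arnold,KS,BV,BL}).

We address two questions. Do the quantities \eqref{two}, divided by $t^\alpha$, converge? And, as Vershik asked, is there a limit shape, i.e., a single convex body to which almost all members of $\cP_t(K)$ are close? For $d=2$ both answers are positive. This is due to B\'ar\'any, Vershik and Sinai for the square \cite{barany95,vershik,sinai} and to B\'ar\'any for general $K$ \cite{barany97}; see \cite{VZ} for large deviations and \cite{jarnik,BP} for the number of vertices. These works use the fact that the edge vectors of a lattice polygon can be chosen freely, provided that their sum is zero. Zonotopes have a similar description in any dimension (see \cite{BBL}). General polytopes with $d\geq3$ do not, since a polytope with prescribed integral facet vectors need not have integral vertices. To our knowledge both questions have remained open for every $d\geq 3$, even for the cube and the ball (for a survey of the subject, see \cite{survey}).

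We answer the first question for all $d$ and $K$. We answer the second for all $K$ when $d=3$, and for ellipsoids in any dimension. In the remaining cases we show that almost all polytopes are close to the set of maximizers of the affine surface area in $K$, but we do not know whether this set is a singleton.

The method is the one used by Anza Hafsa and Mandallena \cite{AHM} for the homogenization of nonconvex integrals (see also \cite{BFM}). One poses Dirichlet problems on small balls, replaces the boundary datum by its tangent model, computes the model problem by a subadditive theorem, and assembles the balls by Vitali's covering theorem. Here the Dirichlet problem is a counting problem, the balls lie in the sphere of normal directions, and the tangent model is a paraboloid. The model problem is not periodic, but it is stationary when the lattice is chosen at random. We return from a random lattice to $\ZZ^d$ by a thickening argument in the spirit of Margulis (see \cite{EM}). Three other borrowings should be mentioned. Vitali coverings at points of second order differentiability are used in the characterization of affine surface area by Ludwig and Reitzner \cite{LR}. Randomly placed lattices are used for integer hulls in \cite{BM}. Our a priori estimate is a local form of those in \cite{KS,BV}.

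\medskip

Section 2 contains the statements: the entropy formula (Theorem \ref{main}), its consequences for limit shapes (Theorems \ref{shape} and \ref{unique} and Corollary \ref{vershik}), and a superadditive theorem which identifies the constant (Theorem \ref{ergodic}). Section 3 collects the tools. Theorem \ref{main} is proved in Section 4, and Theorems \ref{ergodic}, \ref{shape} and \ref{unique} in Section 5.

\subsubsection*{Notation}
We put $m:=d-1$. Lebesgue measure is written $|\cdot|$, and $\sigma$ is the surface measure of the unit sphere $\Sp\subset\RR^d$. The space $\cK$ of nonempty compact convex subsets of $\RR^d$ carries the Hausdorff distance, and $\cB_\eps(L)$ is its open ball of center $L$ and radius $\eps$. The support function of $C\subset\RR^d$ is $h_C(\xi):=\sup_{x\in C}x\cdot\xi$. For $D\subset\RR^m$, $D_\theta$ is the open $\theta$-neighborhood of $D$. With $u\in\Sp$ and $\rho>0$ we use the cones
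\begin{align*}
\widehat D&:=\{\lambda(\eta,1):\lambda>0,\ \eta\in D\},\\
U_\rho(u)&:=\{\lambda(u+\eta):\lambda>0,\ \eta\perp u,\ |\eta|<\rho\},
\end{align*}
and the spherical caps $\omega_\rho(u):=U_\rho(u)\cap\Sp$. If $g(x)=Ax+b$ is invertible and $U$ is a cone, then $g^*U:=(A^{T})^{-1}U$. Finally, $G$ is the group of affine maps of $\RR^d$ with determinant $1$.

\section{Main results}

\subsection{The entropy theorem}
Let $L\in\cK$. By Alexandrov's theorem, $h_L$ has a second order Taylor expansion at $\sigma$-a.e. $u\in\Sp$. Let $f_L(u)$ be the determinant of its Hessian restricted to $u^\perp$. The affine surface area of $L$ is
$$
\Omega(L):=\int_\Sp f_L^{\,d/(d+1)}d\sigma .
$$
To treat both quantities in \eqref{two} at once, we fix $\beta\geq0$ and set, for $\mathcal A\subset\cK$,
$$
Z_t(\mathcal A):=\sum_{P\in\cP_t\cap\mathcal A}e^{\beta v(P)}.
$$
For $\beta=0$ this is the number of polytopes in $\mathcal A$.

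\begin{theorem}\label{main}
For each $d\geq2$ and $\beta\geq0$ there is $c=c_d(\beta)\in(0,\infty)$ such that
$$
\lim_{\eps\to0}\liminf_{t\to\infty}\frac{\log Z_t(\cB_\eps(L))}{t^\alpha}
=\lim_{\eps\to0}\limsup_{t\to\infty}\frac{\log Z_t(\cB_\eps(L))}{t^\alpha}
=c\,\Omega(L)
$$
for all $L\in\cK$. The constant is given by \eqref{cell} below.
\end{theorem}

Covering a compact set by finitely many balls gives the large deviation bounds.

\begin{corollary}\label{ldp}
If $\mathcal O\subset\cK$ is open and $\mathcal C\subset\cK$ is compact, both nonempty, then
$$
\liminf_{t\to\infty}\frac{\log Z_t(\mathcal O)}{t^\alpha}\geq c\sup_{\mathcal O}\Omega
\qquad\hbox{and}\qquad
\limsup_{t\to\infty}\frac{\log Z_t(\mathcal C)}{t^\alpha}\leq c\sup_{\mathcal C}\Omega .
$$
\end{corollary}

\subsection{Limit shapes}
For a convex body $K$ put
$$
\Omega^*(K):=\max\{\Omega(L):L\in\cK,\ L\subset K\},
$$
and let $\cM(K)$ be the set of maximizers. It is nonempty because $\Omega$ is upper semicontinuous.

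\begin{theorem}\label{shape}
For each $d\geq2$ there is $v_d\in(0,\infty)$ such that the following holds for every convex body $K\subset\RR^d$.
\begin{enumerate}[leftmargin=*,label=\rm(\alph*)]
\item $t^{-\alpha}\log\card\cP_t(K)\to c_d(0)\,\Omega^*(K)$ as $t\to\infty$.
\item For each $\eps>0$ there is $a>0$ such that, for large $t$, the proportion of $P\in\cP_t(K)$ with $\dist(P,\cM(K))\geq\eps$ is at most $\exp(-at^\alpha)$.
\item If $P_t$ maximizes $v$ on $\cP_t(K)$, then $t^{-\alpha}v(P_t)\to v_d\,\Omega^*(K)$ and $\dist(P_t,\cM(K))\to0$.
\end{enumerate}
\end{theorem}

So there is a limit shape whenever the maximizer is unique. In the plane, uniqueness is proved in \cite{barany97}. In $\RR^3$ the regularity of maximizers is studied in \cite{STW}, and we prove their uniqueness.

\begin{theorem}\label{unique}
For every convex body $K\subset\RR^3$, the set $\cM(K)$ has exactly one element $K_0$.
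\end{theorem}

\begin{corollary}\label{vershik}
Let $K\subset\RR^3$ be a convex body. As $t\to\infty$, a uniformly chosen element of $\cP_t(K)$ converges in probability to $K_0$. The elements of $\cP_t(K)$ with the most vertices also converge to $K_0$.
\end{corollary}

\begin{remark}
If $K$ is an ellipsoid in $\RR^d$, then $\cM(K)=\{K\}$ by Theorem \ref{facts}(d). Hence Corollary \ref{vershik} holds for ellipsoids in every dimension, with $K_0=K$.
\end{remark}

\begin{remark}
By \cite{barany97,BP} one has $c_2(0)=3(\zeta(3)/(4\zeta(2)))^{1/3}$ and $v_2=3(2\pi)^{-2/3}$. We have no closed form for $d\geq3$. Nor do we treat Arnold's problem of counting unimodular classes of given volume \cite{arnold,BV}, where the rescaled polytopes do not stay in a bounded set.
\end{remark}

\subsection{The cell formula}
For a nonempty closed convex set $C\subset\RR^d$ and $x\in\RR^d$ put
$$
V(x,C):=\{\xi\in\RR^d:x\cdot\xi>h_C(\xi)\}.
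$$
This is a convex cone not containing $0$, and it is nonempty if and only if $x\notin C$.

\begin{definition}\label{adm}
Let $U\subset\RR^d\setminus\{0\}$ be an open cone. A finite, possibly empty, set $F\subset\RR^d$ is {\em $(C,U)$-admissible} if for every $x\in F$:
\begin{enumerate}[leftmargin=*,label=(\alph*)]
\item $V(x,C)\subset U$;
\item some $\xi\in V(x,C)$, called a {\em witness} of $x$, satisfies $x\cdot\xi>x'\cdot\xi$ for all $x'\in F\setminus\{x\}$.
\end{enumerate}
For an affine lattice $\Lambda$, i.e., a translate of a lattice of rank $d$, the {\em local entropy} is
$$
\cE(C,U,\Lambda):=\log\sum_{F}e^{\beta\card F}\in[0,\infty],
$$
where $F$ runs over the $(C,U)$-admissible subsets of $\Lambda$.
\end{definition}

Condition (a) is the Dirichlet condition: adding $F$ to $C$ does not change the support function outside $U$.

The model set is the paraboloid
$$
\Pi:=\{(y,z)\in\RR^m\times\RR:z\leq-|y|^2/2\},\qquad h_\Pi(\eta,1)=q(\eta):=|\eta|^2/2 .
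$$
We have $h_\Pi(\xi)=\infty$ if $\xi\neq0$ and $\xi_d\leq0$. For $x=(y,z)\notin\Pi$, put $r:=(2z+|y|^2)^{1/2}$ and let $B(y,r)$ be the open ball in $\RR^m$. Then
\begin{equation}\label{ball}
x\cdot(\eta,1)-q(\eta)=\tfrac12\big(r^2-|\eta-y|^2\big),\qquad\hbox{so that}\qquad V(x,\Pi)=\widehat{B(y,r)}.
\end{equation}
For a bounded open set $D\subset\RR^m$ we abbreviate $\cE(D,\Lambda):=\cE(\Pi,\widehat D,\Lambda)$. By \eqref{ball} this involves only the points of $\Lambda$ in a bounded set, and it is a finite Borel function of $\Lambda$.

Let $\XX$ be the space of affine lattices of covolume $1$. It is a homogeneous space of $G$ and has a $G$-invariant probability measure $\PP$, which is positive on nonempty open sets. With $Q_r:=(0,r)^m$ we define
\begin{equation}\label{cell}
c=c_d(\beta):=\sup_{r>0}\frac1{r^m}\int_\XX\cE(Q_r,\Lambda)\,d\PP(\Lambda).
\end{equation}
The next result is of Akcoglu--Krengel type (see \cite{AK}). Its statement and proof allow $c=\infty$. This value is excluded in Step 4 of Section 4.

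\begin{theorem}\label{ergodic}
There is $p_d>0$ such that $c_d(\beta)\geq p_d\log(1+e^\beta)$ for all $\beta\geq0$. For every nonempty bounded open convex set $D\subset\RR^m$, the functions $\cE(sD,\cdot)/|sD|$ converge to $c$ in probability as $s\to\infty$.
\end{theorem}

\section{Auxiliary results}

\subsection{Convex bodies}
Let $S_L$ be the surface area measure of $L\in\cK$, a finite measure on $\Sp$. For a polytope, it gives each outer unit facet normal a mass equal to the area of the facet. The following facts are classical; see \cite[\S\S4.2, 8.1 and 10.5]{schneider} and \cite{lutwak,hug}.

\begin{theorem}\label{facts}\
\begin{enumerate}[leftmargin=*,label=\rm(\alph*)]
\item The map $L\mapsto S_L$ is weakly continuous on $\cK$, and $f_L$ is the density of the absolutely continuous part of $S_L$.
\item A convex body is determined up to translation by $S_L$.
\item For a convex body, $\Omega(L)=\int_{\partial L}\kappa^{1/(d+1)}d\mathcal H^m$, where $\kappa$ is the generalized Gauss curvature.
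\item $\Omega(L)^{d+1}\leq d^{d+1}|B^d|^2|L|^{d-1}$, where $B^d$ is the unit ball, and equality holds for ellipsoids.
\item $\Omega$ is upper semicontinuous on $\cK$, and $\Omega(AL+b)=|\det A|^{m/(d+1)}\Omega(L)$.
\end{enumerate}
\end{theorem}

\subsection{Counting facets}
Let $P\in\cP_t$ and let $w\in\ZZ^d$ be primitive. The lattice $\ZZ^d\cap w^\perp$ has covolume $|w|$. Hence the face of $tP$ with outer normal $w$ has $m$-dimensional area $k_P(w)|w|/m!$ for some integer $k_P(w)\geq0$. Writing $W(\omega)$ for the set of primitive $w$ with $w/|w|\in\omega$, we get
\begin{equation}\label{area}
\sum_{w\in W(\omega)}k_P(w)|w|=m!\,t^mS_P(\omega).
\end{equation}
Andrews' theorem \cite{andrews} says that an $m$-dimensional polytope of volume $V$ with vertices in $\ZZ^m$ has at most $C_mV^{(m-1)/(m+1)}$ vertices. So there is $C_0=C_0(d)$ such that the facet with normal $w$ has at most $n(k_P(w))$ vertices, where
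$$
n(0):=0\qquad\hbox{and}\qquad n(j):=C_0\,j^{(d-2)/d}\quad\hbox{for }j\geq1 .
$$

\begin{lemma}\label{apriori}
Let $\omega\subset\Sp$ be closed and let $a>0$. Put
$$
Y_t(\omega,a):=\sum_k\exp\Big(\beta\sum_{w}n(k(w))\Big),
$$
where $k$ runs over the maps $W(\omega)\to\{0,1,2,\dots\}$ with $\sum_wk(w)|w|\leq m!\,t^ma$. Then
$$
\limsup_{t\to\infty}t^{-\alpha}\log Y_t(\omega,a)\leq C(d,\beta)\,\sigma(\omega)^{1/(d+1)}a^{d/(d+1)} .
$$
\end{lemma}

\begin{proof}[\bf Proof of Lemma \ref{apriori}]
Let $\psi(r):=\log\sum_{j\geq0}e^{\beta n(j)-jr}$ for $r>0$. Given $R>0$, multiply each term of $Y_t$ by $\exp\big((m!\,t^ma-\sum_w k(w)|w|)/R\big)\geq1$ and drop the constraint on $k$. This gives
$$
\log Y_t(\omega,a)\leq\frac{m!\,t^ma}{R}+\sum_{w\in W(\omega)}\psi(|w|/R).
$$
The function $\psi$ is continuous, decreasing, and $O(e^{-r})$ at infinity. By Young's inequality, $\beta n(j)\leq jr/2+Cr^{-(d-2)/2}$, so $\psi(r)=O(r^{-(d-2)/2}+|\log r|)$ near $0$. Thus $I:=\int_0^\infty\psi(r)r^{d-1}dr$ is finite. By convergence of Riemann sums, the measures
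$$
R^{-d}\sum_{w\in\ZZ^d\setminus\{0\}}\psi(|w|/R)\,\delta_{w/|w|}
$$
tend weakly to $I\sigma$ as $R\to\infty$. Take $R=\lambda t^{m/(d+1)}$ with $\lambda>0$. As $\omega$ is closed, the upper limit in the statement is at most $m!\,a/\lambda+I\lambda^d\sigma(\omega)$. It remains to take the infimum over $\lambda$.
\end{proof}

By Theorem \ref{facts}(b), a polytope $P\in\cP_t$ is determined by $k_P$ and by its lexicographically first vertex. Moreover $v(P)\leq\sum_wn(k_P(w))$. In a bounded region there are $O(t^d)$ choices for a vertex, and $S_P(\Sp)$ is bounded. So Lemma \ref{apriori} with $\omega=\Sp$ gives
\begin{equation}\label{finite}
\limsup_{t\to\infty}t^{-\alpha}\log Z_t(\mathcal A)<\infty\quad\hbox{for every bounded }\mathcal A\subset\cK .
\end{equation}

\subsection{Properties of the local entropy}
Subsets of admissible sets are admissible, and $\cE(C,U,\Lambda)$ is nondecreasing in $U$.

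\begin{lemma}\label{basic}\
\begin{enumerate}[leftmargin=*,label=\rm(\alph*)]
\item $\cE(gC,g^*U,g\Lambda)=\cE(C,U,\Lambda)$ for every invertible affine map $g$.
\item If $U_1,\dots,U_N\subset U$ are disjoint open cones, then $\cE(C,U,\Lambda)\geq\sum_i\cE(C,U_i,\Lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}[\bf Proof of Lemma \ref{basic}]
Part (a) follows from $(gx-gx')\cdot(A^T)^{-1}\xi=(x-x')\cdot\xi$, where $A$ is the linear part of $g$. For (b), let $F_i$ be $(C,U_i)$-admissible for each $i$. A witness $\xi$ of $x\in F_i$ lies in $U_i$. If $x'\in F_j$ with $j\neq i$, then $\xi\notin V(x',C)$, and so $x'\cdot\xi\leq h_C(\xi)<x\cdot\xi$. Hence $F:=\bigcup_iF_i$ is $(C,U)$-admissible. The union is disjoint and determines its terms, since $F_i=\{x\in F:V(x,C)\subset U_i\}$.
\end{proof}

The paraboloid $\Pi$ is preserved by the maps
$$
T_a(y,z):=\big(y+a,\ z-a\cdot y-|a|^2/2\big)\qquad\hbox{and}\qquad\Delta_s(y,z):=(sy,s^2z),
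$$
where $a\in\RR^m$ and $s>0$. We have $T_a\in G$, $T_aT_b=T_{a+b}$ and $\det\Delta_s=s^{d+1}$. Also $T_a^*\widehat D=\widehat{D+a}$ and $\Delta_s^*\widehat D=\widehat{sD}$. By Lemma \ref{basic}(a),
\begin{equation}\label{sym}
\cE(D+a,T_a\Lambda)=\cE(D,\Lambda)=\cE(sD,\Delta_s\Lambda).
\end{equation}

\section{Proof of the entropy theorem}

We prove Theorem \ref{main} in five steps, with $c$ defined by \eqref{cell}. We use Theorem \ref{ergodic}, whose proof in Section 5 does not depend on the present section.

\medskip

\paragraph{\bf Step 1: from a random lattice to the integer lattice}
Theorem \ref{ergodic} says nothing about a given lattice. It does apply, however, after an arbitrarily small affine perturbation, which may depend on $t$.

\begin{lemma}\label{thick}
Let $O\subset G$ be nonempty and open, and let $D\subset\RR^m$ be nonempty, bounded, open and convex. Then
$$
\limsup_{t\to\infty}\,t^{-\alpha}\inf_{g\in O}\cE(D,g\Lambda_t)\leq c|D|\leq\liminf_{t\to\infty}\,t^{-\alpha}\sup_{g\in O}\cE(D,g\Lambda_t).
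$$
\end{lemma}

\begin{proof}[\bf Proof of Lemma \ref{thick}]
There are a nonempty open set $O'\subset SL_d(\RR)$ and a cube $Q\subset\RR^d$ such that $O$ contains all maps $g(x)=A(x+b)$ with $A\in O'$ and $b\in Q$. Put $s:=t^{d/(d+1)}$. Then $s^m=t^\alpha$, and $M_t:=t^{-1}\Delta_s$ has determinant $1$. By \eqref{sym},
$$
\cE(D,g\Lambda_t)=\cE\big(sD,\ M_tA(\ZZ^d+tb)\big).
$$
Let $Y\subset\XX$ be the set of all translates of the lattices $A\ZZ^d$ with $A\in O'$. It is open and does not depend on $t$. For large $t$ the cube $tQ$ contains a unit cube, so $A(\ZZ^d+tb)$ takes every value in $Y$. Now $\PP(M_tY)=\PP(Y)>0$. Given a neighborhood of $c$ in $[0,\infty]$, Theorem \ref{ergodic} therefore provides, for each large $t$, some $\Lambda\in M_tY$ with $\cE(sD,\Lambda)/|sD|$ in this neighborhood. Since $|sD|=t^\alpha|D|$, both inequalities follow.
\end{proof}

\medskip

\paragraph{\bf Step 2: comparison with the paraboloid}
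For a polytope $P$ and an open cone $U$, let $\ver(P,U)$ be the set of vertices $x$ of $P$ such that $x\cdot\xi=h_P(\xi)$ for some $\xi\in U$.

\begin{lemma}\label{compare}
Let $D\subset\RR^m$ be bounded and open, and let $\theta>0$.
\begin{enumerate}[leftmargin=*,label=\rm(\alph*)]
\item If $C\in\cK$ satisfies $q-\theta^2/2\leq h_C(\cdot,1)\leq q$ on $D_{2\theta}$, then every $(\Pi,\widehat D)$-admissible set is $(C,\widehat{D_\theta})$-admissible.
\item If a $d$-dimensional polytope $P$ satisfies $q<h_P(\cdot,1)\leq q+\theta^2/2$ on $D_{2\theta}$, then $\ver(P,\widehat D)$ is $(\Pi,\widehat{D_{2\theta}})$-admissible.
\end{enumerate}
\end{lemma}

\begin{proof}[\bf Proof of Lemma \ref{compare}]
(a) Let $x=(y,z)$ belong to a $(\Pi,\widehat D)$-admissible set, so that $B(y,r)\subset D$ in the notation of \eqref{ball}. Since $h_C\leq h_\Pi$ on $\widehat D$, we have $V(x,\Pi)\subset V(x,C)$. In particular a witness of $x$ for $\Pi$ is a witness for $C$. If $\eta\in D_{2\theta}$ and $(\eta,1)\in V(x,C)$, then \eqref{ball} gives $|\eta-y|^2<r^2+\theta^2$, whence $\eta\in D_\theta$. Thus
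$$
\emptyset\neq V(x,C)\cap\widehat{D_{2\theta}}\subset\widehat{D_\theta}.
$$
The closure of $\widehat{D_\theta}$ in $\RR^d\setminus\{0\}$ lies in the open set $\widehat{D_{2\theta}}$. So this intersection is open and closed in the connected set $V(x,C)$, and $V(x,C)\subset\widehat{D_\theta}$.

(b) Let $x=(y,z)\in\ver(P,\widehat D)$. The normal cone of $P$ at $x$ is the closure of its interior, and $\widehat D$ is open. Hence there is $\eta_0\in D$ such that $x$ is the only point of $P$ maximizing the scalar product with $(\eta_0,1)$. As $h_P(\eta_0,1)>q(\eta_0)$, the vector $(\eta_0,1)$ is a witness of $x$, and $r_0:=|\eta_0-y|<r$. By \eqref{ball} and the upper bound on $h_P$,
\begin{equation}\label{radius}
r^2-|\eta-y|^2\leq\theta^2\quad\hbox{for all }\eta\in D_{2\theta}.
\end{equation}
If $r_0>\theta$, take $\eta\in[\eta_0,y]$ at distance $\theta$ from $\eta_0$. The left side of \eqref{radius} then exceeds $r_0^2-(r_0-\theta)^2>\theta^2$, which is impossible. So $r_0\leq\theta$, and \eqref{radius} with $\eta=y$ gives $r\leq\theta$. Consequently $B(y,r)\subset B(\eta_0,2\theta)\subset D_{2\theta}$.
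\end{proof}

\medskip

\paragraph{\bf Step 3: blow-up at a regular direction}
Fix $L\in\cK$ and let $\nu:=f_L^{\,d/(d+1)}\sigma$, a measure of total mass $\Omega(L)$. Call $u\in\Sp$ {\em regular} if $h_L$ has a second order expansion at $u$ and
$$
\lim_{\rho\to0}\frac{\nu(\omega_\rho(u))}{\sigma(\omega_\rho(u))}=f_L(u)^{d/(d+1)}>0 .
$$
Almost every $u$ with $f_L(u)>0$ is regular. For an open cone $U$ put
$$
Z_t^\eps(U):=\sum_Fe^{\beta\card F},
$$
where $F$ runs over the distinct sets $\ver(P,U)$ with $P\in\cP_t\cap\cB_\eps(L)$.

\begin{lemma}\label{blowup}
Let $u$ be regular and let $\delta\in(0,1)$. For every sufficiently small $\rho>0$ there is $\eps>0$ such that
\begin{align}
\liminf_{t\to\infty}t^{-\alpha}\cE(L,U_\rho(u),\Lambda_t)&\geq(1-\delta)\,c\,\nu(\omega_\rho(u)),\label{loclow}\\
\limsup_{t\to\infty}t^{-\alpha}\log Z^\eps_t(U_\rho(u))&\leq(1+\delta)\,c\,\nu(\omega_\rho(u)).\label{locup}
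\end{align}
\end{lemma}

\begin{proof}[\bf Proof of Lemma \ref{blowup}]
Let $R$ be a rotation with $Ru=e_d$ and let $x_0:=\nabla h_L(u)$. Then
$$
h_{R(L-x_0)}(\eta,1)=\tfrac12H\eta\cdot\eta+o(|\eta|^2),
$$
where $H$ is positive definite with determinant $f:=f_L(u)$. Put $\lambda:=f^{1/(d+1)}$ and
$$
A(y,z):=(\lambda^{1/2}H^{-1/2}y,\ \lambda z),\qquad g_0(x):=AR(x-x_0),\qquad E:=(\lambda H)^{1/2}B(0,1).
$$
We have $\det A=\lambda^{(d+1)/2}f^{-1/2}=1$, so $g_0\in G$. A direct computation gives
$$
h_{g_0L}(\eta,1)=q(\eta)+o(|\eta|^2),\qquad g_0^*U_\rho(u)=\widehat{\rho E},\qquad|E|=f^{d/(d+1)}|B(0,1)| .
$$
In particular $|\rho E|/\nu(\omega_\rho(u))\to1$ as $\rho\to0$.

Choose $\gamma\in(0,\frac12)$ with $(1-2\gamma)^m>1-\delta$ and $(1+2\gamma)^m<1+\delta$, and then $\vartheta>0$ with $B(0,2\vartheta)\subset\gamma E$. Write $\theta:=\vartheta\rho$ and $E^j:=(1+j\gamma)\rho E$ for $j=-2,\dots,2$. Then $(E^j)_{2\theta}\subset E^{j+1}$ for $j\leq1$. For all small $\rho$ we have
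\begin{equation}\label{volumes}
|E^{-2}|\geq(1-\delta)\nu(\omega_\rho(u)),\qquad|E^2|\leq(1+\delta)\nu(\omega_\rho(u)),
\end{equation}
and $|h_{g_0L}(\cdot,1)-q|\leq\theta^2/8$ on $E^2$. Fix such a $\rho$ and put $U:=U_\rho(u)$.

By continuity there are $\eps>0$ and open neighborhoods $O_\pm\subset G$ of the maps $g_0\pm\frac14\theta^2e_d$ such that, for all $g\in O_\pm$ and $C\in\cB_\eps(L)$,
$$
\Big|h_{gC}(\cdot,1)-q\mp\frac{\theta^2}4\Big|<\frac{\theta^2}4\ \hbox{ on }E^2
\qquad\hbox{and}\qquad
\widehat{E^{-1}}\subset g^*U\subset\widehat{E^1}.
$$
For $g\in O_-$, Lemma \ref{compare}(a) with $D=E^{-2}$ and $C=gL$ yields
$$
\cE(L,U,\Lambda_t)=\cE(gL,g^*U,g\Lambda_t)\geq\cE(E^{-2},g\Lambda_t).
$$
For $g\in O_+$ and $P\in\cP_t\cap\cB_\eps(L)$, the set $g(\ver(P,U))$ is contained in $\ver(gP,\widehat{E^1})$. By Lemma \ref{compare}(b) it is a $(\Pi,\widehat{E^2})$-admissible subset of $g\Lambda_t$. Therefore
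$$
\log Z_t^\eps(U)\leq\cE(E^2,g\Lambda_t).
$$
Take the supremum over $g\in O_-$ in the first inequality and the infimum over $g\in O_+$ in the second. Then \eqref{loclow} and \eqref{locup} follow from Lemma \ref{thick} and \eqref{volumes}.
\end{proof}

\medskip

\paragraph{\bf Step 4: the lower bound and the finiteness of the constant}
Assume first that $L$ has interior points. We claim that, for $\rho\leq1$,
\begin{equation}\label{near}
\emptyset\neq V(x,L)\subset U_\rho(u)\quad\Longrightarrow\quad\dist(x,L)\leq2\rho\diam L .
\end{equation}
Indeed, let $p$ be the point of $L$ nearest to $x$ and let $\xi:=(x-p)/|x-p|$. Then $\xi\in V(x,L)$, so $\xi\in\omega_\rho(u)$. Hence there is $\xi'\in\Sp\setminus\omega_\rho(u)$ with $|\xi-\xi'|\leq\rho$, and $\xi\cdot\xi'\geq\frac12$. Since $x\cdot\xi'\leq h_L(\xi')$ and $(p'-p)\cdot\xi\leq0$ for all $p'\in L$, we obtain
$$
\tfrac12|x-p|\leq(x-p)\cdot\xi'\leq\max_{p'\in L}\,(p'-p)\cdot(\xi'-\xi)\leq\rho\diam L .
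$$

Fix $\eps>0$ and $\delta\in(0,1)$. By Vitali's covering theorem there are finitely many disjoint caps $\omega_i=\omega_{\rho_i}(u_i)$ with regular centers which satisfy \eqref{loclow} and
$$
\rho_i\leq1,\qquad 2\rho_i\diam L<\eps,\qquad\sum_i\nu(\omega_i)\geq(1-\delta)\Omega(L).
$$
Put $U_i:=U_{\rho_i}(u_i)$. Choose an $(L,U_i)$-admissible set $F_i\subset\Lambda_t$ for each $i$, and let
$$
F:=\bigcup_iF_i,\qquad P:=\conv\big(F\cup(L\cap\Lambda_t)\big).
$$
As $t\to\infty$, $\conv(L\cap\Lambda_t)$ tends to $L$. Together with \eqref{near}, this shows that $P\in\cP_t\cap\cB_\eps(L)$ for large $t$, whatever the choice of the $F_i$. By the proof of Lemma \ref{basic}(b), each point of $F$ has a witness relative to the whole of $F$. Hence $F$ is exactly the set of vertices of $P$ outside $L$. So $P$ determines all the $F_i$, and $v(P)\geq\sum_i\card F_i$. It follows that
$$
\log Z_t(\cB_\eps(L))\geq\sum_i\cE(L,U_i,\Lambda_t).
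$$
Applying \eqref{loclow} and letting $\delta\to0$, we get
\begin{equation}\label{lower}
\liminf_{t\to\infty}t^{-\alpha}\log Z_t(\cB_\eps(L))\geq c\,\Omega(L),
\end{equation}
with the convention $\infty\cdot0=0$. When $L$ is a ball, \eqref{lower} and \eqref{finite} show that $c<\infty$.

If $L$ has no interior points, then $\Omega(L)=0$. In this case \eqref{lower} holds because $\cB_\eps(L)$ contains a convex body, and so meets $\cP_t$ for large $t$.

\medskip

\paragraph{\bf Step 5: the upper bound}
Fix $L\in\cK$ and $\delta\in(0,1)$. By Theorem \ref{facts}(a) and the differentiation theorem for measures, $\sigma$-a.e. $u$ either is regular or satisfies
$$
\lim_{\rho\to0}S_L\big(\overline{\omega_\rho(u)}\big)/\sigma(\omega_\rho(u))=0.
$$
Vitali's covering theorem then gives two finite families of open caps $\{\omega_i\}_{i\in I}$ and $\{\omega'_j\}_{j\in J}$, all with disjoint closures, such that:
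\begin{itemize}[leftmargin=*]
\item each $\omega_i=U_i\cap\Sp$ satisfies \eqref{locup} for some $\eps_i>0$;
\item the closed set $N_1:=\bigcup_j\overline{\omega'_j}$ satisfies $S_L(N_1)<\delta$;
\item the closed set $N_2:=\Sp\setminus\big(\bigcup_i\omega_i\cup\bigcup_j\omega'_j\big)$ satisfies $\sigma(N_2)\leq\delta$.
\end{itemize}
By weak continuity there is a positive $\eps$, smaller than every $\eps_i$, such that all $P\in\cB_\eps(L)$ satisfy
$$
S_P(N_1)\leq\delta\qquad\hbox{and}\qquad S_P(N_2)\leq a:=S_L(\Sp)+1 .
$$

With $P\in\cP_t\cap\cB_\eps(L)$ we associate the sets $\ver(P,U_i)$ for $i\in I$, the restrictions of $k_P$ to $W(N_1)$ and $W(N_2)$, and the lexicographically first vertex of $P$. These data determine $P$. Indeed, the face of $P$ with outer normal $\xi\in U_i$ is the convex hull of the maximizers of $x\cdot\xi$ in $\ver(P,U_i)$. Since the $\omega_i$, $N_1$ and $N_2$ cover $\Sp$, the data determine $S_P$, and Theorem \ref{facts}(b) applies. Furthermore every vertex lies on a facet, so
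$$
v(P)\leq\sum_{i\in I}\card\ver(P,U_i)+\sum_{w\in W(N_1)}n(k_P(w))+\sum_{w\in W(N_2)}n(k_P(w)).
$$
In view of \eqref{area} we conclude that, for $t\geq 1$,
$$
Z_t(\cB_\eps(L))\leq Ct^d\;Y_t(N_1,\delta)\;Y_t(N_2,a)\prod_{i\in I}Z_t^{\eps_i}(U_i).
$$
By Lemma \ref{apriori} and \eqref{locup},
$$
\limsup_{t\to\infty}t^{-\alpha}\log Z_t(\cB_\eps(L))\leq(1+\delta)\,c\,\Omega(L)+C(d,\beta,L)\,\delta^{1/(d+1)} .
$$
The left side is nondecreasing in $\eps$, and $\delta$ is arbitrary. Together with \eqref{lower}, this proves Theorem \ref{main}.\qed

\section{Proof of the superadditive and limit shape theorems}

We start with Theorem \ref{ergodic}, and then turn to Theorems \ref{shape} and \ref{unique}.

\begin{proof}[\bf Proof of Theorem \ref{ergodic}]
In the notation of \eqref{ball}, the points $x\notin\Pi$ with $\overline{B(y,r)}\subset Q_1$ form a nonempty open set. Let $p_d>0$ be the probability that $\Lambda$ contains such a point $x$. In that event $\emptyset$ and $\{x\}$ are both admissible, so $c\geq p_d\log(1+e^\beta)$.

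\smallskip

\paragraph{\bf Ergodicity}
Let $\varphi\in L^2(\XX)$ be invariant under all $T_a$. We show that $\varphi$ is constant, by Mautner's argument. The group $G$ acts on $L^2(\XX)$ by a strongly continuous unitary representation. Let $\mathsf t_b\in G$ be the translation by $b\in\RR^d$. For $\lambda\in\RR$, $\eps>0$ and $a=-\lambda e_1/\eps$ we have $T_a\mathsf t_{(\eps e_1,0)}T_{-a}=\mathsf t_{(\eps e_1,\lambda)}$. Hence
$$
\|\mathsf t_{(\eps e_1,\lambda)}\varphi-\varphi\|_2=\|\mathsf t_{(\eps e_1,0)}\varphi-\varphi\|_2 .
$$
Letting $\eps\to0$ shows that $\varphi$ is invariant under translations parallel to $e_d$.

The space $\XX$ fibers over $SL_d(\RR)/SL_d(\ZZ)$, and the fiber over a lattice $\Gamma$ is the torus $\RR^d/\Gamma$ with its Haar measure. For almost every $\Gamma$, no nonzero vector of the dual lattice is orthogonal to $e_d$, so the flow in direction $e_d$ is ergodic on this torus. Thus $\varphi$ is a function of $\Gamma$ alone. It is invariant under the linear parts of the $T_a$. By Moore's theorem \cite{moore}, every closed noncompact subgroup of $SL_d(\RR)$ acts ergodically on $SL_d(\RR)/SL_d(\ZZ)$. So $\varphi$ is constant.

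\smallskip

\paragraph{\bf The bound from below}
Put $X_s:=\cE(sD,\cdot)/|sD|$. Fix $r>0$ and a nonempty open convex set $D'$ with $\overline{D'}\subset D$. For large $s$ we have $sD'+Q_r\subset sD$. Apply Lemma \ref{basic}(b) to the disjoint cubes $a+Q_r$ with $a\in(a_0+r\ZZ^m)\cap sD'$, and average over $a_0\in Q_r$. By \eqref{sym} we get, for every $N>0$,
$$
\cE(sD,\Lambda)\geq\frac1{r^m}\int_{sD'}\min\{\cE(Q_r,T_{-a}\Lambda),N\}\,da .
$$
By the mean ergodic theorem, the right side divided by $|sD'|$ tends in $L^2(\XX)$ to the constant $r^{-m}\int_\XX\min\{\cE(Q_r,\cdot),N\}\,d\PP$. As $N$, $D'$ and $r$ are arbitrary,
\begin{equation}\label{below}
\lim_{s\to\infty}\PP(X_s\geq c')=1\quad\hbox{for every }c'<c .
\end{equation}
This is the assertion when $c=\infty$.

\smallskip

\paragraph{\bf The bound from above}
Let $c<\infty$ and $\eps>0$. Choose an open cube $Q\supset D$ and finitely many disjoint open cubes $Q^i\subset Q\setminus\overline D$, all parallel to the axes, with $\sum_i|Q^i|\geq|Q|-|D|-\eps$. By Lemma \ref{basic}(b), \eqref{sym} and \eqref{cell},
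$$
\int_\XX\cE(sD,\cdot)\,d\PP+\sum_i\int_\XX\cE(sQ^i,\cdot)\,d\PP\leq\int_\XX\cE(sQ,\cdot)\,d\PP\leq c\,|sQ| .
$$
Divide by $s^m$, apply \eqref{below} to each $Q^i$, and let $\eps\to0$. This gives $\limsup_{s}\int X_s\,d\PP\leq c$. Since $X_s\geq0$, \eqref{below} also gives $\int(c-X_s)^+d\PP\to0$. From $|X_s-c|=X_s-c+2(c-X_s)^+$ we conclude that $X_s\to c$ in $L^1(\XX)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{shape}]
The set $\mathcal C:=\{L\in\cK:L\subset K\}$ is compact, and $\mathcal O:=\{L\in\cK:L\subset\operatorname{int}K\}$ is open. By shrinking a maximizer towards an interior point of $K$, we see that $\sup_{\mathcal O}\Omega=\Omega^*(K)$. Corollary \ref{ldp} then gives, for all $\beta\geq0$,
\begin{equation}\label{pressure}
\lim_{t\to\infty}t^{-\alpha}\log\sum_{P\in\cP_t(K)}e^{\beta v(P)}=c_d(\beta)\,\Omega^*(K).
\end{equation}
The case $\beta=0$ is (a).

The set $\mathcal C_\eps:=\{L\in\mathcal C:\dist(L,\cM(K))\geq\eps\}$ is compact. If it is nonempty, upper semicontinuity gives $\sup_{\mathcal C_\eps}\Omega<\Omega^*(K)$. So (b) follows from (a) and Corollary \ref{ldp}.

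For (c), put $v_d:=\inf_{\beta>0}c_d(\beta)/\beta$. Then $v_d\geq p_d>0$ by Theorem \ref{ergodic}. We have
$$
\beta v(P_t)\leq\log\sum_{P\in\cP_t(K)}e^{\beta v(P)}\leq\beta v(P_t)+\log\card\cP_t(K).
$$
By \eqref{pressure}, for every $\beta>0$,
$$
\Big(v_d-\frac{c_d(0)}\beta\Big)\Omega^*(K)\leq\liminf_{t\to\infty}\frac{v(P_t)}{t^\alpha}\leq\limsup_{t\to\infty}\frac{v(P_t)}{t^\alpha}\leq\frac{c_d(\beta)}\beta\,\Omega^*(K).
$$
Let $\beta\to\infty$ on the left and take the infimum over $\beta$ on the right. This gives $t^{-\alpha}v(P_t)\to v_d\Omega^*(K)$. If $P_t\in\mathcal C_\eps$ along a sequence $t\to\infty$, Corollary \ref{ldp} would bound this limit by $v_d\sup_{\mathcal C_\eps}\Omega$, which is smaller. Hence $\dist(P_t,\cM(K))\to0$.
\end{proof}

The proof of Theorem \ref{unique} uses a variant of the fiber combinations of McMullen \cite{mcmullen}. Let $L_0,L_1\subset\RR^3$ be convex bodies and let $e$ be a unit vector. Write $\{x\cdot e:x\in L_i\}=[a_i,a_i+\ell_i]$, so that $\ell_i$ is the width of $L_i$ in direction $e$, and put $\tau_i(x):=(x\cdot e-a_i)/\ell_i$. Define
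$$
L_0\#_eL_1:=\Big\{\frac{x_0+x_1}2:\ x_0\in L_0,\ x_1\in L_1,\ \tau_0(x_0)=\tau_1(x_1)\Big\}.
$$
This is a compact convex subset of $\frac12(L_0+L_1)$. Its width in direction $e$ is $\ell:=\frac12(\ell_0+\ell_1)$.

\begin{lemma}\label{concave}
There is $L\in\cK$ with $L\subset L_0\#_eL_1$ and
\begin{equation}\label{conc}
\frac{\Omega(L)}{\sqrt\ell}\geq\frac12\Big(\frac{\Omega(L_0)}{\sqrt{\ell_0}}+\frac{\Omega(L_1)}{\sqrt{\ell_1}}\Big).
\end{equation}
\end{lemma}

\begin{proof}[\bf Proof of Lemma \ref{concave}]
We may take $e=e_3$.

\smallskip

\paragraph{\bf Case 1: both boundaries are smooth with positive curvature}
Let $\mathbf n:=(\cos\phi,\sin\phi)$ and $\mathbf n':=(-\sin\phi,\cos\phi)$. Let $p(\phi,z)$ be the support function, evaluated at $\mathbf n$, of the horizontal section of $L_i$ at height $z$. Apart from its top and bottom points, $\partial L_i$ is parametrized by $X(\phi,z):=(p\,\mathbf n+p_\phi\mathbf n',z)$. With $\varrho:=p+p_{\phi\phi}>0$ and $N:=(\mathbf n,-p_z)$ we have
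$$
X_\phi\times X_z=\varrho N,\qquad X_{\phi\phi}\cdot N=-\varrho,\qquad X_{\phi z}\cdot N=0,\qquad X_{zz}\cdot N=p_{zz}<0 .
$$
Consequently
$$
\kappa^{1/4}d\mathcal H^2=\big(\det\big[X_{jk}\cdot(X_\phi\times X_z)\big]\big)^{1/4}d\phi\,dz=\varrho^{3/4}(-p_{zz})^{1/4}d\phi\,dz .
$$
Put $p^i(\phi,\tau):=p(\phi,a_i+\ell_i\tau)$. By Theorem \ref{facts}(c),
\begin{equation}\label{slices}
\frac{\Omega(L_i)}{\sqrt{\ell_i}}=\int_0^1\int_0^{2\pi}(p^i+p^i_{\phi\phi})^{3/4}(-p^i_{\tau\tau})^{1/4}\,d\phi\,d\tau .
\end{equation}
The section of $L:=L_0\#_eL_1$ at relative height $\tau$ has support function $\frac12(p^0+p^1)(\cdot,\tau)$. Its top and bottom sections are single points. So the same computation gives \eqref{slices} for $L$, with $\ell$ and $\frac12(p^0+p^1)$ in place of $\ell_i$ and $p^i$. Now \eqref{conc} follows from the concavity of $(a,b)\mapsto a^{3/4}b^{1/4}$ on $(0,\infty)^2$.

\smallskip

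\paragraph{\bf Case 2: general bodies}
Let $\chi$ be a smooth radial probability density supported in the unit ball of $\RR^3$. For $k\geq2$ put
$$
h_i^k(\xi):=\int_{\RR^3}h_{L_i}\big(\xi+k^{-1}|\xi|w\big)\chi(w)\,dw+k^{-1}|\xi| .
$$
The integral is a support function which is smooth away from $0$ (see \cite[\S3.4]{schneider}). Hence $h_i^k$ is the support function of a body $L_i^k$ as in Case 1, and $L_i^k\to L_i$.

Suppose that $h_{L_i}$ has a second order expansion at $u\in\Sp$. Then $D^2h_i^k(u)\to D^2h_{L_i}(u)$. Indeed, this is clear if $h_{L_i}$ is replaced by its Taylor polynomial at $u$. The contribution of the remainder tends to $0$, because the remainder is $o(k^{-2})$ on the ball of radius $1/k$ about $u$, while the second derivatives of the integral kernel are $O(k^5)$. By Fatou's lemma, $\liminf_k\Omega(L_i^k)\geq\Omega(L_i)$.

A subsequence of $L_0^k\#_eL_1^k$ converges to some $L\in\cK$, and $L\subset L_0\#_eL_1$ by the definition of $\#_e$. Case 1 and the upper semicontinuity of $\Omega$ give \eqref{conc}.
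\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{unique}]
Let $L_0,L_1\in\cM(K)$. Since $K$ contains a ball, $\Omega^*(K)>0$, and so both sets have interior points. Let $e$ be any unit vector and let $L$ be given by Lemma \ref{concave}. Then $L\subset K$, and
$$
\Omega^*(K)\geq\Omega(L)\geq\frac{\sqrt\ell}2\Big(\frac1{\sqrt{\ell_0}}+\frac1{\sqrt{\ell_1}}\Big)\Omega^*(K)\geq\Omega^*(K).
$$
The function $s\mapsto s^{-1/2}$ is strictly convex, so the last inequality is strict unless $\ell_0=\ell_1$. We conclude that any two maximizers have the same width in every direction, and that $L$ is a maximizer. Thus $L$ is a convex subset of $\frac12(L_0+L_1)$ with the same width in every direction, and the two sets coincide. Therefore
\begin{equation}\label{equal}
L_0\#_eL_1=\tfrac12(L_0+L_1)\quad\hbox{for every unit vector }e .
\end{equation}

Let $\xi$ be a point at which $h_{L_0}$ and $h_{L_1}$ are both differentiable. Then $x_i:=\nabla h_{L_i}(\xi)$ is the only maximizer of $x\cdot\xi$ in $L_i$. So $\frac12(x_0+x_1)$ can be written in only one way as the midpoint of a point of $L_0$ and a point of $L_1$. By \eqref{equal} we have $\tau_0(x_0)=\tau_1(x_1)$. Since $\ell_0=\ell_1$, this means that $(x_1-x_0)\cdot e=a_1-a_0$, which does not depend on $\xi$. Taking $e=e_1,e_2,e_3$, we find that the Lipschitz function $h_{L_1}-h_{L_0}$ has a constant gradient $b$ almost everywhere. Hence $L_1=L_0+b$.

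Suppose that $b\neq0$. Take $e:=b/|b|$ and $g(x):=x+\tau_0(x)b$. For $x\in L_0$ the point $g(x)$ lies on the segment $[x,x+b]$, so $gL_0\subset K$. The affine map $g$ has determinant $1+|b|/\ell_0>1$. By Theorem \ref{facts}(e), $\Omega(gL_0)>\Omega^*(K)$, a contradiction. Thus $L_0=L_1$.
\end{proof}

\end{document}
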